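\documentclass[leqno]{amsart}
\usepackage{amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title{Smooth Collisionless Plasmas That Do Not Scatter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct $C^\infty$, compactly supported, spherically symmetric data for the multispecies Vlasov-Poisson system in $\R^3$ whose electric field decays exactly like $t^{-5/3}$ and whose charge density decays exactly like $t^{-2}$. This disproves the conjecture that all smooth plasmas disperse at the rates $t^{-2}$ and $t^{-3}$. It also shows that the decay hypotheses in the conditional theorems of Pankavich and Schaeffer are sharp. Modified scattering in $L^\infty$ fails for every species, and the net charge may be prescribed freely. The solutions approach a self-similar state in which light electrons, focused through the origin, hold back heavy ions.
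\end{abstract}

\maketitle

\section{Introduction}

When collisions and magnetic effects are negligible, a plasma of $N$ species, with charges $q_\alpha$ and masses $m_\alpha>0$, is described by phase space densities $f^\alpha(t,x,v)\ge0$, $x,v\in\R^3$, that solve
\begin{equation}\tag{VP}\label{VP}
\left\{\begin{aligned}
&\partial_t f^\alpha+v\cdot\nabla_xf^\alpha+\kappa_\alpha E\cdot\nabla_vf^\alpha=0,\qquad \kappa_\alpha=q_\alpha/m_\alpha,\\
&E=\nabla_x\Delta_x^{-1}\rho,\qquad \rho=\sum_{\alpha=1}^Nq_\alpha\int f^\alpha\,dv .
\end{aligned}\right.
\end{equation}
Data in $C_c^\infty(\R^6)$ launch global smooth solutions, which depend continuously on the data over bounded time intervals \cite{LP,Pf,Sch91,Rein}. Free streaming would give
\begin{equation}\tag{D}\label{D}
\|E(t)\|_\infty\lesssim t^{-2},\qquad \|\rho(t)\|_\infty\lesssim t^{-3},
\end{equation}
and the basic question about large times is whether every smooth solution obeys these bounds. The expectation that it does is stated for \eqref{VP} in \cite{P22}; see also \cite{Rein}.

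The bounds \eqref{D} hold for small data \cite{BD}, and such solutions undergo modified scattering \cite{CK,IPWW}. They hold for large spherically symmetric data of one species \cite{Horst,P21}, and these solutions are asymptotically stable \cite{Big}. Neutral plasmas can decay faster \cite{MPB}. For general data the field energy tends to zero \cite{IR,Per}, and for one species the velocity support stays bounded \cite{Wang}. In the other direction, focusing can make the field and density arbitrarily large at a given finite time \cite{BCP}.

The results closest to ours are two conditional theorems. Schaeffer \cite{Sch21} showed that $\|\rho(t)\|_\infty\lesssim t^{-q}$ for some $q>2$ implies \eqref{D}. Pankavich \cite{P22} showed that the hypothesis
\begin{equation}\tag{A}\label{A}
\|E(t)\|_\infty\lesssim t^{-p}\quad\text{for some }p>5/3
\end{equation}
implies \eqref{D}, uniform convergence of the spatial averages $\int f^\alpha dx$, and modified scattering in $L^\infty$. We show that \eqref{A} can fail for $C_c^\infty$ data, and that it can fail at exactly the endpoint.

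\subsection{Overview and Organization}
We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ if also $B\lesssim A$. Spherical symmetry means invariance under simultaneous rotation of $x$ and $v$. We use the similarity variables
\begin{equation}\label{var}
\tau=\ln(1+t),\qquad y=(1+t)^{-1/3}x,\qquad w=(1+t)^{2/3}v-\tfrac13y .
\end{equation}
They come from the scaling of \eqref{VP} that leaves the values of $f^\alpha$ unchanged.

\subsection{Main Results}

\begin{theorem}\label{T1}
There are $N\in\mathbb N$, charges $q_\alpha\in\{\pm1\}$ and masses $m_\alpha>0$ with the following property. For every $\mathcal M\in\R$ there are nonnegative, spherically symmetric data $f_0^\alpha\in C_c^\infty(\R^6)$ of net charge $\mathcal M$ whose solution satisfies:
\begin{enumerate}
\item For all large $t$,
$$\|E(t)\|_\infty\asymp t^{-5/3},\qquad \|\rho(t)\|_\infty\asymp t^{-2}.$$
\item There are $R,c>0$ and a $C^1$ field $\bar\cE\not\equiv0$ such that
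$$\sup_{|y|\le R}\big|(1+t)^{5/3}E(t,(1+t)^{1/3}y)-\bar\cE(y)\big|\lesssim(1+t)^{-c}.$$
\item There are constants $\bar f_\alpha>0$ such that
$$f^\alpha(t,x,v)=\bar f_\alpha\quad\text{whenever}\quad |x|\le c(1+t)^{1/3},\ \ |v|\le c(1+t)^{-2/3}.$$
Hence $\int f^\alpha(t,x,0)\,dx\gtrsim t$, and there is no function $\xi(t,v)$ for which $f^\alpha(t,x+\xi(t,v),v)$ converges uniformly to a limit vanishing at infinity.
\end{enumerate}
\end{theorem}

So neither $p>5/3$ in \cite{P22} nor $q>2$ in its density version can be relaxed to equality, even for smooth, symmetric, neutral plasmas. Also, the decay theorem of \cite{Horst} does not extend to charges of both signs. The limit in part (2) is the field of an exact solution of water-bag type, meaning that each species takes a single nonzero value.

\begin{theorem}\label{T2}
There are species as above, constants $R,\bar f_\alpha>0$, and bounded spherically symmetric neighborhoods $B_\alpha\subset\{|y|\le R\}$ of the origin of $\R^6$, such that $f^\alpha=\bar f_\alpha\one_{B_\alpha}(y,w)$ is a weak solution of \eqref{VP} in $|x|<R(1+t)^{1/3}$, with $E$ given by Gauss's law. The field is $(1+t)^{-5/3}\bar\cE(y)$, where $\bar\cE\in C^1$ and $\bar\cE\not\equiv0$. Each $B_\alpha$ is the bag of a regular well in the sense of Section \ref{ss:wells}, and
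\begin{equation}\label{far}
|\kappa_\alpha|\,\bar M\le R^3/100,\qquad \bar M:=\tfrac1{4\pi}\textstyle\sum_\alpha\bar f_\alpha|B_\alpha| .
\end{equation}
\end{theorem}

\begin{remark}
The species form four groups, two of each sign, with very large mass ratios. The masses are produced by the construction, and we do not estimate $N$. Both signs of charge are essential to the mechanism, so nothing is claimed for a single species.
\end{remark}

\subsection{Strategy of the Proof}
In the variables \eqref{var}, a particle in a stationary field moves in a potential with negative friction. A filled potential well therefore overflows steadily without ever emptying. Since the distribution is constant in the well, the data need no fine structure there. The difficulty is that the well for each sign of charge must be made by the overflow of the other sign.

We use two groups of heavy ions, with enclosed charges $P_1,P_2$, and two groups of light electrons, with enclosed charges $-Q_1,-Q_2$. In terms of a large parameter $b$ they are arranged as follows.
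$$\begin{array}{c|c|l}
\text{radius}&\text{dominant group}&\text{effect}\\ \hline
r\ll b^{-1/10}&Q_1&\text{well for }P_1\\
b^{-1/10}\ll r\ll1&P_1&\text{well for }Q_1\text{ and }Q_2\\
1\ll r\ll b^2&Q_2&\text{well for }P_2,\text{ drives electrons outward}\\
r\gg b^2&P_2&\text{turns electrons back}
\end{array}$$
Escaping ions enclose a charge proportional to $r^{3/2}$. The electron well is a small crater on top of a high hill. Electrons leave it with little angular momentum and then pass repeatedly close to the origin, so they enclose a charge proportional to $r$. They can thus dominate near the center while being negligible where they turn. All orbits can then be estimated in a prescribed field, and a fixed point theorem gives Theorem \ref{T2}.

Smoothing the edges of the bags produces a decaying error. The linearized evolution is a contraction plus a compact operator, and Brouwer's theorem removes its finitely many non-decaying modes. This last step follows a standard scheme in singularity formation, as in \cite{MRRS}. Building a potential from trapped populations goes back to \cite{BGK}, and self-similar collisionless flows are familiar from gravitational infall \cite{FG}.

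Section \ref{s:pre} treats orbits and wells. Sections \ref{s:ion} and \ref{s:el} estimate the ions and the electrons. Section \ref{s:pert} studies perturbations of the profile, and Section \ref{s:proofs} proves the theorems.

\section{Preliminaries}\label{s:pre}

\subsection{Orbits in the Similarity Frame}
Put $F^\alpha(\tau,y,w)=f^\alpha(t,x,v)$, $\varrho=(1+t)^2\rho=\sum q_\alpha\int F^\alpha dw$, and $\cE=(1+t)^{5/3}E$. In spherical symmetry,
$$\cE=Q\,\frac y{r^3},\qquad Q(r)=\int_0^r\varrho(s)s^2ds,\qquad r=|y| .$$
A species with charge-to-mass ratio $\kappa$ is constant along the orbits of
$$\dot y=w,\qquad \dot w=\tfrac13w+\tfrac29y+\kappa\cE,$$
where a dot denotes $d/d\tau$. This flow multiplies volumes by $e^\tau$. The quantities $u=\dot r$, $L=|y\times w|$ and $p=w-\frac23y$ satisfy
\begin{equation}\label{uLp}
\dot u=\tfrac13u+\tfrac29r+\frac{\kappa Q}{r^2}+\frac{L^2}{r^3},\qquad \dot L=\tfrac13L,\qquad \dot p=-\tfrac13p+\kappa\cE .
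\end{equation}
On symmetric sets, $dy\,dw=4\pi^2dr\,du\,d(L^2)$.

For the rest of this section $\varrho$ is independent of $\tau$, bounded, and continuous on $(0,R]$. Then $\cE$ is Lipschitz. Orbits are followed only while they remain in $\cD=\{(y,w):|y|\le R\}$. Let $\psi'=Q/r^2$, $U=-\kappa\psi-r^2/9$ and $H=\frac12|w|^2+U$. Then
\begin{equation}\label{HV}
\dot H=\tfrac13|w|^2,\qquad \frac{d}{d\tau}(y\cdot w)=|w|^2+\tfrac13y\cdot w-rU' .
\end{equation}
Define
$$\Omega(r)=\int_0^r\frac{|Q(s)|}{s^2}ds+\sup_{s\le r}\frac{|Q(s)|}s,\qquad \theta(r)=\frac{\sqrt{2|\kappa|\Omega(r)}}r .$$

\begin{lemma}\label{speed}
An orbit that is bounded in the past, and has so far stayed in $\{r\le\bar r\}$, satisfies $|p|^2\le2|\kappa|\Omega(\bar r)$. If $\theta\le\frac1{10}$ on $[R_0,R]$, such orbits have $|w|\le R_0$ for $r\le R_0$ and $|p|\le\theta(r)r$ for $r\ge R_0$. In that case, if $B$ is an open union of such orbits and $M(r)=|B\cap\{|y|<r\}|$, then
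$$\left|\ln\frac{M(r')\,r'^{-3/2}}{M(r)\,r^{-3/2}}\right|\le3\int_r^{r'}\theta(s)\frac{ds}s,\qquad R_0\le r\le r'\le R .$$
\end{lemma}

\begin{proof}
The function $G=\frac12|p|^2-\kappa\psi$ is a one-particle form of the functional of \cite{IR,Per}. It satisfies $\dot G=-\frac23(G+\kappa\psi+\kappa Q/r)$. So $G$ is at most the supremum of $-\kappa\psi-\kappa Q/r$ over the past, which is the first claim. Whenever the orbit reaches a new largest radius $r\ge R_0$, it has $|u-\frac23r|\le\theta r$. Hence it keeps moving outward. The travel time from $r$ to $r'$ differs from $\frac32\ln(r'/r)$ by at most $3\int_r^{r'}\theta\,ds/s$, and volumes grow like $e^\tau$.
\end{proof}

\begin{lemma}\label{sard}
Fix $r'\le R$. For almost every $\kappa$, the maximum of $U$ on $[0,r']$ is attained at one point only, and all critical points of $U$ in $(0,R)$ are nondegenerate.
\end{lemma}

\begin{proof}
The maximum is a convex function of $\kappa$. Where it is differentiable, all maximizers have the same value of $\psi$, hence of $r$. The second claim is Sard's theorem for the $C^1$ function $Q/r^3$, since $U'=-r(\frac29+\kappa Q/r^3)$.
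\end{proof}

\subsection{Wells and Their Bags}\label{ss:wells}
We call $(\kappa,r_*)$ a \emph{well} if $\theta\le\frac1{10}$ on $[R/2,R]$, $0<r_*<R/2$, and
$$U'(r_*)=0>U''(r_*),\qquad U<H_*:=U(r_*)\ \text{ on }[0,r_*).$$
The set $W=\{r<r_*,\,H<H_*\}$ is open and backward invariant, and it contains the origin. The \emph{bag} $B\subset\cD$ is the union of the orbits meeting $W$. It is relatively open. Let $\Gamma$ be the union of the orbits that tend to $\Sigma=\{r=r_*,\,w=0\}$ as $\tau\to-\infty$. On $(B\cup\Gamma)\setminus W$ we have $H\ge H_*$. By Lemma \ref{speed}, $B\cup\Gamma$ is bounded, and on it $u\ge0.56\,r$ for $r\ge R/2$.

The well is \emph{regular} if the closure of $B\cup\Gamma$ contains no equilibrium with $r>r_*$. A \emph{perturbed orbit} is an orbit in a Lipschitz field $\cE+e(\tau,r)y/r$.

\begin{lemma}\label{bag}
A regular well has the following properties.
\begin{enumerate}
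\item $\Gamma$ is a compact null set, the boundary of $B$ in $\cD$ lies in $\Gamma$, and $\int\one_B\,dw$ is continuous at $y=0$.
\item For each $\delta>0$ there is $\delta'>0$ such that, if $|e|\le\delta'$, perturbed orbits starting within $\delta'$ of $\Gamma$ stay within $\delta$ of $\Gamma$ until they leave $\cD$.
\end{enumerate}
If $\varrho$ is also continuous at $0$, then:
\begin{enumerate}\setcounter{enumi}{2}
\item $\Gamma$ is a $C^1$ hypersurface, $\cH^5(\Gamma\cap\{|y|=r\})=0$ for every $r$, and $\int_\Gamma|y|^{-2}d\cH^5<\infty$. Every slice $\{w:(y,w)\in\Gamma\}$ is null.
\item There are $\mu,\delta_0>0$ with the following property. Let $|e|\le\delta_0$, and let $|\partial_re|\le\delta_0$ on $[r_*/2,R/2]$. Let $Z_\sigma$ be the set of points within $\delta_0$ of $\Gamma$ whose perturbed orbit, started at a given time, stays in $\cD$ for a time $\sigma$. Then
$$|Z_\sigma|+\int_{\Gamma\cap Z_\sigma}|y|^{-2}d\cH^5\lesssim e^{-(1+2\mu)\sigma}.$$
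\end{enumerate}
\end{lemma}

\begin{proof}
In the variables $(r,u,L^2)$ the system is $C^1$ near $(r_*,0,0)$, with eigenvalues $-\lambda$, $\frac13+\lambda$, $\frac23$ for some $\lambda>0$. Use linear coordinates $(\xi,\eta,L^2)$, where $\xi$ is the eigenfunctional for $-\lambda$ and $\eta$ is the expanding eigenfunctional of the plane $L=0$. In a small box $O$ the local unstable manifold is a $C^1$ graph $\xi=h(\eta,L^2)$ of small slope. With $\Delta=\xi-h$, perturbed orbits in $O$ satisfy
\begin{equation}\label{Delta}
\tfrac{d}{d\tau}|\Delta|\le-\tfrac\lambda2|\Delta|+C|e| .
\end{equation}

By \eqref{HV}, limit sets consist of equilibria. An orbit of $\Gamma\setminus\Sigma$ that stayed in $\cD$ would accumulate at an equilibrium with $H>H_*$, hence with $r>r_*$. So all these orbits leave $\cD$, and they do so transversally. By compactness there is $T$ such that every point of $\Gamma$, other than those of the graph in $\frac12O$, leaves within time $T$. Thus $\Gamma$ is swept out by the graph in bounded time, and it is compact and null. The backward orbit of a boundary point of $B$ stays in $\overline B\setminus W$. It can accumulate only on $\Sigma$, so the point lies in $\Gamma$. Up to rotation, $\Gamma\cap\{L=0\}$ consists of $\Sigma$ and two orbits, each crossing $y=0$ finitely often. So the slice of $\Gamma$ at $y=0$ is null, and dominated convergence completes (1). Part (2) follows from \eqref{Delta} in $O$ and from Gronwall's inequality during the remaining time $T$.

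Now let $\varrho$ be continuous, so that $\cE\in C^1$. The gradient of $\Delta$ in $\R^6$ does not vanish near $\Sigma$, so $\Gamma$ is a $C^1$ hypersurface. It meets $\{|y|=r\}$ transversally off the four-dimensional set where $u=0$. This gives the claim on spheres, and by symmetry the claim on slices. At a point $(0,w_0)\in\Gamma$ we have $w_0\ne0$. The normal there is fixed by rotations about $w_0$, so it has the form $(a w_0,a'w_0)$. It is orthogonal to the flow direction $(w_0,w_0/3)$, so $a'\neq0$. Hence $\Gamma$ is transversal to $\{y=0\}$, and $\cH^5(\Gamma\cap\{|y|<r\})\lesssim r^3$. This proves (3).

For (4) we may take $\sigma$ large. Points of $Z_\sigma$ then stay in $O$ for a time $\sigma-T-1$, so initially $L^2\lesssim e^{-2\sigma/3}$. Take two such points with the same $L$ and $\Delta$. Their difference solves a linear system whose matrix is close to $\mathrm{diag}(-\lambda,\frac13+\lambda)$. It starts and remains in the cone $|\xi_1-\xi_2|\le|\eta_1-\eta_2|$, where it grows at rate at least $\frac13+\frac\lambda2$. So initially $|\eta_1-\eta_2|\lesssim e^{-(1/3+\lambda/2)\sigma}$. Lebesgue measure is a multiple of $d\Delta\,d\eta\,d(L^2)$, and $\cH^5\asymp d\eta\,d(L^2)$ on the graph. Thus (4) holds with $\mu=\lambda/4$.
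\end{proof}

\section{Admissible Fields and the Ions}\label{s:ion}

We choose a large absolute constant $K_1$, then $K_2$ large depending on $K_1$, and finally $b$ large. In Sections \ref{s:ion} and \ref{s:el}, unmarked constants are absolute. A subscript $1$, as in $\lesssim_1$ or $C_1$, allows dependence on $K_1$. A subscript $2$ allows dependence on $K_1$ and $K_2$. The symbol $o(\cdot)$ refers to $b\to\infty$. Set $R=b^5$ and
$$(d_1,a_1,\beta_1,\gamma_1)=(b^{-1/5},b^{-3/20},b^{-1/20},1),\qquad (d_2,a_2,\beta_2,\gamma_2)=(b,b^{3/2},b^2,b).$$
Write $Q_i^0(r)=\beta_ir\min(1,r/d_i)^2$. Let $\cS$ be the set of quadruples $S=(P_1,P_2,Q_1,Q_2)$ of functions of the form $\int_0^rn(s)s^2ds$, with densities $n\in C((0,R])$, $0\le n\le b^{100}$, such that
\begin{align}
&P_i\le b^{1/100}\gamma_ir^{3/2}\min(1,r/a_i)^{3/2},&&\Big|\frac{P_i}{\gamma_ir^{3/2}}-1\Big|\le b^{-1/100}\ \text{ if }r\ge b^{1/20}a_i,\label{SP}\\
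&Q_i\le K_2Q_i^0\Big(1+\frac r{b^3d_i}\Big)^{1/2},&&Q_i\ge Q_i^0/K_2\ \text{ if }r\le b^2,\label{SQ}\\
&r^3/K_1\le Q_2\le K_1r^3\ \text{ if }r\le b^{1/2}.\label{SC}
\end{align}
We give $\cS$ the topology of locally uniform convergence of the densities on $(0,R]$. It is closed and convex. It is nonempty, as $P_i=\gamma_ir^3/(a_i^{3/2}+r^{3/2})$, $Q_i=\beta_ir^3/(d_i^2+r^2)$ shows. To $S$ we attach
$$Q=P_1+P_2-Q_1-Q_2,$$
and we normalize $\psi$ by $\psi(b^2)=2b^2$. Put $r_1=4K_1$, $\psi_*=\max_{[0,r_1]}\psi$ and $r_0=(\psi_*/2b)^2$.

\begin{lemma}\label{shape}
Uniformly on $\cS$:
\begin{enumerate}
\item $\Omega(r_1)\lesssim_11$, and $Q/r\le2r^{1/2}+o(1)$ on $[0,r_1]$. Also $\psi\le\psi_*-c_1$ on $[0,c_1]$ for some $c_1>0$.
\item $Q\le-Q_2/2$ on $[r_1,b^{1.9}]$, and $Q\le2br^{3/2}$ for $r\ge b^{1.9}$.
\item For $r\ge b^2$,
$$|\psi-2br^{1/2}|+|r\psi'-br^{1/2}|\le br^{1/2}\big(C_2(b^2/r)^{1/3}+Cb^{-1/100}\big).$$
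For $r\ge b^{5/2}$ we have $\Omega(r)\lesssim br^{1/2}$.
\item $\psi_*\asymp_2b^2\ln b$, so that $r_0\asymp_2b^2\ln^2b$. On $[0,b^2\ln b]$ we have $-o(\psi_*)\le\psi\le\psi_*$ and $r\psi'=o(\psi_*)$. On $[b^{1.1},b^2\ln b]$ we have $\psi_*-\psi\gtrsim_2\psi_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $[0,r_1]$ the terms $Q_1$ and $P_2$ contribute $o(1)$ to $\Omega$, and
$$\psi(r)-\psi(0)=2r^{1/2}-\int_0^rQ_2\,s^{-2}ds+o(1).$$
With \eqref{SC} this gives (1). On $[r_1,b^{1.9}]$ we have $P_1\le2r^{3/2}\le Q_2/4$ and $P_2=o(Q_2)$, which gives (2). For $r\ge b^2$,
$$|Q-br^{3/2}|\le2K_2b^2r+2b^{0.99}r^{3/2},\qquad \int_0^r\frac{P_1+P_2}{s^2}ds\lesssim br^{1/2}.$$
Moreover
$$\int_0^{b^2}\frac{Q_1+Q_2}{s^2}ds\lesssim_2b^2\ln b,\qquad \int_b^{b^{1.1}}\frac{Q_2}{s^2}ds\ge\frac{b^2\ln b}{10K_2}.$$
These four bounds and (2) yield (3) and (4).
\end{proof}

From now on $M(r)=|B\cap\{|y|<r\}|$ for the bag under discussion.

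\begin{lemma}\label{ions}
Let $S\in\cS$ and $i\in\{1,2\}$. There are $\kappa\in(0,2b)$ and a neighborhood of $S$ on which $\kappa$ has a regular well, with $r_*$ depending continuously on the quadruple. The function $\widetilde P_i=\gamma_iR^{3/2}M/M(R)$ satisfies \eqref{SP}, and the factor multiplying $M$ is at most $b^3$.
\end{lemma}

\begin{proof}
Drop the index $i$ and take $\kappa\in(a^2/\beta,\,2a^2/\beta)$. By \eqref{SP} and \eqref{SQ},
$$\Omega(r)\lesssim_2\beta_1\ln b+b^{0.01}r^{1/2}+r^2\qquad\text{and}\qquad\Omega(r)\lesssim_2\beta_2\ln b+b^{1.01}r^{1/2}.$$
Use the first bound for $i=1$, where $\kappa\asymp b^{-1/4}$, and the second for $i=2$, where $\kappa\asymp b$. In both cases
$$\theta(r)^2\lesssim_2(a/r)^{3/2}\ln b+b^{-1/4},\qquad r\ge a.$$
So Lemma \ref{speed} applies with $R_0=a\ln b$, and $U'<0$ on $[R_0,R]$. The ratio $M(r)r^{-3/2}$ is constant up to a factor $1+o(1)$ on $[R_0,R]$, and up to a factor $1+o(b^{-1/100})$ on $[b^{1/20}a,R]$.

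Next, $\int_0^a(P_1+P_2)s^{-2}ds=o(\beta)$, while $Q_i\ge\beta r/K_2$ on $[d,a]$. Hence there is $c_2>0$ such that $U(a)-U(r)\ge a^2$ for $r\le c_2a$. The maximum of $U$ on $[0,R]$ is therefore attained in $(c_2a,R_0)$. By Lemma \ref{sard} choose $\kappa$ so that the maximizer $r_*$ is unique and nondegenerate. This persists near $S$. The well is regular because $U<H_*$ beyond $r_*$.

The set $W$ contains $\{|y|\le c_2a,\ |w|\le a\}$, so $M(R_0)\gtrsim_2a^6$. The factor multiplying $M$ is thus $\lesssim_2\gamma a^{-9/2}\ln^{3/2}b$. For $r\le R_0$ we have $M(r)\lesssim r^3R_0^3$, and so $\widetilde P_i\lesssim_2\gamma r^3a^{-3/2}\ln^{9/2}b$. This proves \eqref{SP}.
\end{proof}

\section{Focusing of the Electrons}\label{s:el}

Fix $S\in\cS$ and $i\in\{1,2\}$, and write $d=d_i$, $\beta=\beta_i$. We take $\kappa=-k$, where
$$kb=\tfrac29Y^{3/2},\qquad Y_0<Y<AY_0,\qquad Y_0=d\,b^{1/2}r_0^{5/4},$$
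and $A$ is an absolute constant chosen in Lemma \ref{tune}. Electrons first turn back near radius $r_0$, and they escape near radius $Y$. An electron turning at radius $s$ will have typical speed $V(s)$ and will gain energy of order $g(s)$ per passage, where
$$V(s)=(kb)^{1/2}s^{1/4},\qquad g(s)=sV(s).$$
Put $g_0=g(r_0)$ and $\Lambda=(Y/r_0)^{3/4}$. Then
\begin{equation}\label{sizes}
\begin{gathered}
V(s)/s=\tfrac{\sqrt2}3(Y/s)^{3/4},\qquad g_0=\sqrt k\,Y_0/d\ge b^3\sqrt k,\qquad k=o(g_0),\\
b^3d\le Y\le b^{4.1},\qquad b^3\le k\le b^{5.1},\qquad (bd)^{3/4}\le\Lambda\le b^{1.55}.
\end{gathered}
\end{equation}
Let $H_*=\max_{[0,r_1]}U=(2+o(1))V(r_0)^2$. By Lemma \ref{shape}, $U<H_*$ on $[r_1,b^2\ln b]$, and for $r\ge b^2\ln b$,
\begin{equation}\label{Uform}
U=V(r)^2\big(2-\tfrac12(r/Y)^{3/2}+o(1)\big),\qquad rU'=V(r)^2\big(1-(r/Y)^{3/2}+o(1)\big).
\end{equation}
An orbit that crosses $[Y/8,Y/4]$ with $H\ge U(Y/2)$ gains energy at least $2c_*Y^2$, with $c_*>0$ absolute. Fix an absolute $\eps_0\in(0,\frac16)$ so small that
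\begin{equation}\label{eps0}
\max_{[0,R]}U\le U((1-3\eps_0)Y)+c_*Y^2,
\end{equation}
and put $Y'=(1-\eps_0)Y$. By an \emph{apocenter of size $s$} we mean a point with
$$r=s\in[r_0/2,Y'],\qquad u=0,\qquad H\ge H_*+c_0g_0,\qquad L\le b^{-2.9}g(s).$$
The absolute constant $c_0$ is fixed in Lemma \ref{history}. For the radial orbit at rest at radius $s$, let $\cR(s)$ be the next turning radius.

\subsection{A Single Passage}

\begin{lemma}\label{pass}
An orbit issued from an apocenter of size $s$ falls to a single minimum of $r$. It then rises until it turns at some radius $s^+\le Y'$ or crosses $r=Y'$. Write $V=V(s)$ and $g=g(s)$. On this passage:
\begin{enumerate}
\item $r\lesssim s$, $|w|\lesssim V$ and $H\asymp V^2$. The duration is $\asymp s/V$, and $H$ increases by $\asymp g$.
\item For every $\bar r>0$, the time spent in $\{r<\bar r\}$ is $\lesssim\omega\bar r/V$. Here $\omega=1$ if $s\ge8r_0$, and $\omega=\Lambda^{1/2}$ otherwise.
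\item If the orbit turns at $s^+$ with energy $H^+$, the duration equals $\frac{15}2(1+O(\epsilon(s)))\ln(H^+/H)$, where
$$\epsilon(s)=(r_0/s)^{1/3}+(s/Y)^{3/4}+b^{-1/100}.$$
\item If $U(s)\ge H_*+c_0g_0$ and $\cR(s)\le Y'-\eps_0Y/2$, the orbit does turn, and $|U(s^+)-U(\cR(s))|\lesssim b^{-2}g$.
\end{enumerate}
\end{lemma}

\begin{proof}
The passage will last a time $O(1)$, so by continuity we may use $L\lesssim b^{-2.9}g$ throughout.

\emph{The region $r\le s/100$.} We have $H\ge1.4V^2$, and $U\le0.21V^2$ for $r\ge b^2\ln b$. For smaller $r$ we have $U\le H_*$. Also $H_*\le0.71V^2$ if $s\ge8r_0$, while $g_0\asymp V^2/\Lambda$ otherwise. With Lemma \ref{shape}(4) this gives
\begin{equation}\label{wlow}
|w|\gtrsim V/\omega,\qquad |w|\gtrsim_2V\ \text{ if }r\ge b^{1.1},\qquad |w|\ge V\ \text{ if }r\ge b^2\ln b\text{ or }s\ge8r_0 .
\end{equation}
Next, $rU'\le kQ/r$. The right side is at most $C_1k$ on $[0,r_1]$, negative on $[r_1,b^{1.9}]$, and at most $2V(r)^2$ beyond. Hence $rU'\le|w|^2/2$. Since also $r\le|w|/2$, \eqref{HV} gives
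\begin{equation}\label{convex}
\tfrac d{d\tau}(y\cdot w)\ge\tfrac14|w|^2 .
\end{equation}
So $r$ has a single minimum. In a ball $\{r<\bar r\}$ with $\bar r\le s/100$, the orbit spends time at most $4\bar r/\min|w|$ and gains energy $O(\bar r\max|w|)$. If $s<8r_0$, then $L/r=o(V)$ for $r\ge b^{1.1}$, so $|u|\asymp|w|$ there, and $\omega b^{1.1}\le b^2$. In all cases, therefore, the time in $\{r<b^2\ln b\}$ is $o(r_0/V)$, and the time in $\{r<s/100\}$ is $O(s/V)$.

\emph{The region $s/100\le r\le Y'$.} Here $\dot u=u/3-\Theta$, with $\Theta=U'-L^2/r^3\asymp V(r)^2/r$. So the fall takes time $O(s/V)$. As $U\ge-o(V^2)$ on $[0,Y]$, we have $\dot H\le H$. Thus $H\asymp V^2$ and $|w|\lesssim V$ during any bounded time. On the rise to a radius $r$ we have $\int\Theta\,d\tau\le CV+r/3$. So the elapsed time is $\lesssim r/V(r)\lesssim1$, and then $r\lesssim s$ by \eqref{Uform}. The lower bounds in (1) come from the crossing of $[s/200,s/100]$. This proves (1) and (2).

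For (3), integrate the second identity of \eqref{HV} between the two turning points. This gives
$$\int H\,d\tau=\tfrac{15}2(H^+-H)+\int\big(U-2rU'+\tfrac23y\cdot w\big)d\tau .$$
For $r\ge b^2\ln b$ the last integrand is $O(\epsilon(s)V^2)$ by Lemma \ref{shape}(3). For smaller $r$ it is $O(V^2)$, and this occupies a fraction $o(r_0/s)$ of the time. Finally, $H$ varies by a factor $1+O(s/V)$. This proves (3).

For (4) put $\bar r=b^{-2}s$. Since $L/\bar r=o(V/\omega)$, the orbit enters $\{r<\bar r\}$, and $|u|\ge L/r$ on $[\bar r,s/100]$. Inside that ball, both it and the radial orbit gain $O(b^{-2}g)$. Outside, regard their energies $H,\widetilde H$ as functions of $r$ on each leg. Then
$$\Big|\frac{dH}{dr}\Big|=\frac{|u|}3+\frac{L^2}{3r^2|u|},\qquad \Big|\frac{d\widetilde H}{dr}\Big|=\frac{|\tilde u|}3,\qquad \big||u|-|\tilde u|\big|\le\frac Lr+\frac{2|H-\widetilde H|}{|u|}.$$
The terms containing $L$ integrate to $O(L\ln b)$. The initial difference is $L^2/2s^2\le b^{-2}g$, and $\int dr/|u|\lesssim1$. By Gronwall's inequality, $|H-\widetilde H|\lesssim b^{-2}g$ until one of the two orbits turns. At that radius the other has $u^2\lesssim b^{-2}g$. Since $\Theta\gtrsim V$, it stops within time $O(1)$ and gains only $O(b^{-2}g)$ more.
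\end{proof}

\subsection{Many Passages and Escape}
An \emph{exit orbit} starts at time $0$ with $r=r_1$, $u\ge0$, $H\ge H_*$ and $|w|\le C_1\sqrt k$. We take $C_1$ large enough to include two cases. One is the \emph{reference orbit}, with $L=0$ and $H=H_*$. The other, by Lemma \ref{speed}, is any orbit bounded in the past that first reaches $r_1$ with $H\ge H_*$.

\begin{lemma}\label{history}
Until an exit orbit crosses $r=Y'$, its outer turning points are apocenters. Their sizes $s_j$ and times $\tau_j$ satisfy $s_1=(1+o(1))r_0$, $\tau_1=o(1)$, $U(s_j)\ge H_*+2c_0g_0$, and
\begin{equation}\label{law}
e^{\tau_j}\asymp(s_j/r_0)^{15/4},\qquad L(\tau_j)\asymp L(0)\,g(s_j)/g_0 .
\end{equation}
For $x\le1$, there are $O(x^{-3/4})$ apocenters with $xY/2<s_j\le xY$. There are $\asymp\Lambda$ apocenters with $s_j<(1-2\eps_0)Y$. The values of $U(s_1)$ for different exit orbits differ by $o(g_0)$.
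\end{lemma}

\begin{proof}
The radial force is outward on $[r_1,b^{1.9}]$, and it is $\gtrsim_1k$ on $[r_1,2r_1]$. So the orbit reaches $b^{1.1}$ in time $O_1(b^{1.1}/\sqrt k)=o(1)$, with
$$H=H_*+O_1\big(k+b^{1.1}V(r_0)\big)=H_*+o(g_0).$$
The rest of the rise, and its comparison with the reference orbit, are as in Lemma \ref{pass}. In crossing $[r_0/8,r_0/4]$ the orbit gains at least $3c_0g_0$, which defines $c_0$. Since $g_0=o(H_*)$, the claims about $s_1$ follow.

Each later passage increases $\ln H$ by $\asymp(s_j/Y)^{3/4}$, and $H\asymp V(s_j)^2$. This gives the two counts. Summing over dyadic ranges of $s$ also gives $\sum_j\epsilon(s_j)\ln(H_{j+1}/H_j)\lesssim1$. So Lemma \ref{pass}(3) yields $\tau_j=\frac{15}4\ln(s_j/r_0)+O(1)$, which is \eqref{law}. In particular $L(\tau_j)\lesssim_1b^{-3}g(s_j)$. Thus each new turning point is an apocenter, and the induction continues.
\end{proof}

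An orbit could linger near the unstable equilibria at $r\approx Y$, and it would then carry a large weight $e^\tau$. We choose $k$ so that no exit orbit does.

\begin{lemma}\label{tune}
There are $Y\in(Y_0,AY_0)$ and a neighborhood of $S$ on which the following holds. The maximum $H_*$ is attained at a single nondegenerate point $r_*\in(c_1,r_1)$, and $(-k,r_*)$ is a regular well. Every exit orbit has a last apocenter, of size at least $(1-3\eps_0)Y$. Within a further time $O(1)$ it reaches a radius $R_0=CY$ beyond which $\theta\le\frac1{10}(R_0/r)^{3/4}$.
\end{lemma}

\begin{proof}
Suppose that for no $Y\in(Y_0,AY_0)$ the reference orbit has an apocenter of size exactly $(1-2\eps_0)Y$. Then the number of its smaller apocenters is locally constant in $Y$, hence constant. But this number is $\asymp(Y/r_0)^{3/4}$, with constants independent of $A$. This is impossible for large $A$. So for some $m\lesssim\Lambda$ and an open set of $Y$, the $m$th apocenter $\tilde s_m$ of the reference orbit satisfies
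$$|\tilde s_m-(1-2\eps_0)Y|<\eps_0Y/4 .$$
In this set choose $Y$ by Lemma \ref{sard}. These conditions persist near $S$.

Radial orbits move on a line through the origin. They form a planar system whose flow multiplies area by $e^{\tau/3}$, and whose flux through the axis $w=0$ is $|dU|$. Hence $U(\cR^n(s))$ is a locally Lipschitz function of $U(s)$ with derivative $e^{\sigma/3}$, where $\sigma$ is the duration of the $n$ passages. As in \eqref{law}, this derivative is $\asymp g(\cR^n(s))/g(s)$, provided $\cR^n(s)\le Y'$.

Now take any exit orbit. We use Lemma \ref{history} for its first apocenter and Lemma \ref{pass}(4) for the later ones. By induction on $j\le m$, with a continuity argument in $s$ at each step, $\cR^{m-j}(s_j)$ is defined and
$$|U(\cR^{m-j}(s_j))-U(\tilde s_m)|\lesssim(o(1)+jb^{-2})Y^2=o(Y^2).$$
Thus $s_m=\tilde s_m+o(Y)$. By \eqref{eps0}, after the next fall $H\ge\max U+c_*Y^2$. So the orbit rises from $Y/4$ to $CY$ with $u\gtrsim Y$. The bound on $\theta$ follows from Lemma \ref{shape}(3).

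It remains to check regularity. Points of $\overline{B\cup\Gamma}$ with $r_*<r\le b^2\ln b$ have $H\ge H_*>U$. On $[b^2\ln b,Y']$ we have $U'>0$. Points with $r>Y'$ have $|w|\gtrsim Y$. None of these is an equilibrium.
\end{proof}

\subsection{The Electron Density}
Every orbit of $B$ with $L>0$ reaches $r_1$, since $L$ grows exponentially. It first does so with $u>0$, since the force there is outward. Lebesgue measure on $B$ is therefore $e^\sigma d\sigma$ times the flux measure on these first crossings, where $\sigma$ is the time since the crossing. Let $\Phi(\ell)$ be the flux of the crossings with $L^2\le k\ell$.

\begin{lemma}\label{flux}
There are $\cA\asymp_1k^{3/2}$ and $\ell_0\gtrsim_11$ such that
$$\cA\ell/256\le\Phi(\ell)\le2\cA\ell\quad\text{for }\ell\le\ell_0,\qquad \Phi(\infty)\lesssim_1\cA .$$
\end{lemma}

\begin{proof}
Let $\cV(\ell)$ be the volume of the part of $B$ where $\sigma<0$ and $L^2\le k\ell$. There $r\le r_1$ and $|w|\lesssim_1\sqrt k$, so $\cV\lesssim_1k^{3/2}$. Let $J\asymp_1\sqrt k$ be the area of $W\cap\{L=0\}$ in the $(r,u)$ plane, and put $\cA=4\pi^2kJ$.

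Given $\eta>0$, Lemma \ref{shape}(1) gives $r_\eta>0$ with $rU'\le\eta k$ on $[0,r_\eta]$. Let $\ell_0\le\eta r_\eta^2$. Consider an orbit segment in $\{r\le r_1\}$ with $H\ge H_*+\eta k$ and $L^2\le k\ell_0$. It satisfies \eqref{convex} for $r\le r_\eta$, and $u^2\ge\eta k$ for $r\ge r_\eta$. So it lasts at most $C(\eta,K_1)k^{-1/2}$ and gains energy $o(k)$. Hence the set measured by $\cV(\ell_0)$ lies in
$$W\cup\{r\le r_1,\ H_*\le H\le H_*+2\eta k\}.$$
Its slices at fixed $L$ have area at most $J+4r_1\sqrt{\eta k}$. They contain the slices of $W$, whose area is at least $J-2\sqrt k\int_0^{r_1}\min(\sqrt{\ell_0}/r,C_1)\,dr$. Choosing $\eta$ and then $\ell_0$ small depending on $K_1$, we obtain $\cA\ell/2\le\cV(\ell)\le2\cA\ell$ for $\ell\le\ell_0$.

Since $L^2$ grows like $e^{2\sigma/3}$,
$$\cV(\ell)=\int\min\big(1,(\ell/\ell')^{3/2}\big)\,d\Phi(\ell').$$
Therefore $\Phi\le\cV$ and $\cV(\ell/64)\le\Phi(\ell)+\cV(\ell)/512$. The lemma follows.
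\end{proof}

\begin{lemma}\label{electrons}
For the well of Lemma \ref{tune}, the function $\widetilde Q_i=\beta d\,b^{-3}M/M(d/b)$ satisfies \eqref{SQ}, and also \eqref{SC} if $i=2$. The factor multiplying $M$ is at most $b^3$.
\end{lemma}

\begin{proof}
Put $\cN=\cA\,(Y/r_0)^{15/4}/Y$. Group the passages dyadically by $s_j\asymp xY$. By \eqref{law} and \eqref{sizes}, an orbit that exits with $L^2=k\ell$ has $L\asymp\sqrt\ell\,xd\,V(s_j)$ on such a passage. It can enter $\{|y|<r\}$ only if $\ell\lesssim r^2/(xd)^2$. The group contains $O(x^{-3/4})$ passages. Each has weight $e^\sigma\asymp(xY/r_0)^{15/4}$ and spends time $O(\omega rx^{-1/4}/Y)$ in the ball. So the group contributes to $M(r)$ at most
$$C\,\cN r\,\omega\,x^{11/4}\,\cA^{-1}\Phi\big(Cr^2/(xd)^2\big).$$
By Lemma \ref{flux} this is $\lesssim_1\omega x^{3/4}\,\cN r\min(1,r/d)^2$. The constant is absolute when $r\le b^{-1/2}d$ and $x\ge b^{-1/4}$. Groups with $\omega>1$ have $\omega x^{3/4}\lesssim\Lambda^{-1/2}$. Thus the sum of $\omega x^{3/4}$ over all groups is $O(1)$, and the sum over $x<b^{-1/4}$ is $o(1)$. The final rise from $Y'$ to $R_0$ adds $O_1(\cN Y)$.

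The part of $B$ that precedes the first apocenter contributes $O_1(k^{3/2}\min(r,1)^3)$. This is $o(\cN r\min(1,r/d)^2)$, because for both values of $d$,
\begin{equation}\label{crater}
k^{3/2}/\cN\lesssim_1r_0(bd)^{-11/4}=o\big(\min(1,d^{-2})\big).
\end{equation}

For the lower bound let $r\le b^2$, and use only the last passage. On it, $|w|\asymp Y$ near the center, so the least radius is $L/|w|\asymp\sqrt\ell\,d$. If $\ell\le cr^2/d^2$, the orbit spends time $\gtrsim r/Y$ in the ball. So $M(r)\gtrsim\cN r\,\cA^{-1}\Phi(cr^2/d^2)$. Altogether,
$$M(r)\asymp\cN r^3/d^2\ \text{ for }r\le b^{-1/2}d,\qquad M(r)\asymp_1\cN r\min(1,r/d)^2\ \text{ for }r\le b^2,$$
and the second upper bound holds up to $R_0$. For $r\ge R_0$, Lemma \ref{speed} gives $M(r)\lesssim_1\cN r(r/Y)^{1/2}$.

The factor multiplying $M$ is $\asymp\beta/\cN$, which is at most $b^3$ by \eqref{crater}. The first relation above has absolute constants, and it fixes $K_1$. The others depend only on $K_1$, and they fix $K_2$.
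\end{proof}

\section{Perturbations of the Self-Similar Solution}\label{s:pert}

In this section $\bar F^\alpha=\bar f_\alpha\one_{B_\alpha}$ is any profile as in Theorem \ref{T2}, with enclosed charge $\bar Q$ and density $\bar\varrho$. Constants may depend on it. Let $\mu$ be the least of the exponents from Lemma \ref{bag}(4). Let $X=\{\phi\in C[0,R]:\phi(0)=0\}$, with the supremum norm. By Lemma \ref{bag},
$$\nu_\alpha=-\frac{q_\alpha\kappa_\alpha}{4\pi}\,\frac y{|y|^3}\cdot\nabla_w\bar F^\alpha$$
is a finite measure with $|\nu_\alpha|\lesssim|y|^{-2}\cH^5|_{\Gamma_\alpha}$.

Given an enclosed charge $\bar Q(r)+\varphi(\tau,r)$, let $y^\varphi_\alpha(\tau;\sigma,z)$ be the position at time $\tau$ of the orbit that is at $z=(y,w)$ at time $\sigma$. Define
$$[\cK^\varphi(\tau,\sigma)\phi](r)=e^{\tau-\sigma}\sum_\alpha\int\one_{\{|y^\varphi_\alpha(\tau;\sigma,z)|<r\}}\,\phi(|y|)\,d\nu_\alpha(z),$$
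where orbits that have left $\cD$ are discarded. For $\varphi=0$ we write $\cK(\tau-\sigma)$.

\begin{lemma}\label{kernel}
The operators $\cK(\sigma)$ are compact on $X$ and norm continuous in $\sigma\ge0$, and $\|\cK(\sigma)\|\lesssim e^{-2\mu\sigma}$. Let $\eta>0$. If $e=\varphi/r^2$ satisfies the hypotheses of Lemma \ref{bag}(4) for each species and $\sup|e|$ is small enough, then
$$\|\cK^\varphi(\tau,\sigma)-\cK(\tau-\sigma)\|\le\eta e^{-\mu(\tau-\sigma)} .$$
\end{lemma}

\begin{proof}
By Lemma \ref{bag}(4), both kernels are $O(e^{-2\mu(\tau-\sigma)})$. So it suffices to consider bounded $\tau-\sigma$. The unperturbed flow is $C^1$ and preserves $\Gamma_\alpha$. By Lemma \ref{bag}(3) and compactness, the $|\nu_\alpha|$-measure of $\{z:\,||y^0_\alpha(\tau;\sigma,z)|-r|\le\delta\}$ then tends to $0$ with $\delta$, uniformly in $r$ and in bounded $\tau-\sigma$. A small change of $r$, of the time, or of the field alters the indicator only on a set of this kind. This gives equicontinuity, norm continuity and the last claim.
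\end{proof}

We now define the data. Fix a finite-dimensional space $Z\subset C_c^\infty((-\infty,0)\times(0,R])$. For small $\zeta\in Z$, transport $\bar F^\alpha$ in $\cD$ from the distant past to $\tau=0$, using the prescribed charge $\bar Q+\zeta$ and zero inflow. Call the result $F_\zeta^\alpha$, and extend it by zero. Let $F^\alpha(0)$ be its convolution with a nonnegative radial mollifier of width $\delta$ on $\R^6$.

To obtain net charge $\mathcal M$, add to one species of the required sign a nonnegative multiple of a fixed smooth symmetric bump supported in $\{r\ge R',\,u>r/2\}$. Let $m(\tau,r)=\frac1{4\pi}\sum_\alpha\int_{|y|<r}F^\alpha\,dy\,dw$. We take $R'$ so large that $m(0,r)\le2\bar M(r/R)^2$ for $r\ge R$.

These data are nonnegative, symmetric and in $C_c^\infty$, and they depend continuously on $\zeta$. Let $Q(\tau,r)$ be the enclosed charge of the resulting solution of \eqref{VP}. On $[0,R]$ put $\varphi=Q-\bar Q$ for $\tau\ge0$, and $\varphi=\zeta$ for $\tau<0$. Note that $\|\varphi(0)\|\to0$ as $\zeta,\delta\to0$.

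\begin{lemma}\label{nonlin}
For each $\eta>0$ there is $\eps_1>0$ with the following property. Suppose $\|\zeta\|\le\eps_1$, $\delta\le\eps_1$, and $\|\varphi(\tau)\|\le\eps_1$ on $[0,T]$. Then on $[0,T]$:
\begin{enumerate}
\item $\|\cE\|_{L^\infty(\R^3)}+\|\varrho\|_{L^\infty(\R^3)}\le C$, and $|\varphi(\tau,r)|/r^2\lesssim\|\varphi(\tau)\|^{1/3}$.
\item $F^\alpha=\bar F^\alpha$ at points with $|y|\le R/2$ whose distance from $\Gamma_\alpha$ exceeds $\eta$.
\item With $\vartheta(\delta)\to0$ as $\delta\to0$, independently of $\zeta$ and $T$,
$$\Big\|\varphi(\tau)-\int_{-\infty}^\tau\cK(\tau-\sigma)\varphi(\sigma)d\sigma\Big\|\le\eta\int_{-\infty}^\tau e^{-\mu(\tau-\sigma)}\|\varphi(\sigma)\|d\sigma+\vartheta(\delta)e^{-\mu\tau}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Put $e=\varphi/r^2$. Assume, on an initial time interval, that $|e|\le\delta'$ for $r\le R$ and $|\cE|\le3\bar M/R^2$ for $r\ge R$, where $\delta'$ is small. An orbit can enter or leave $B_\alpha$ only through $\Gamma_\alpha$. By Lemma \ref{bag}(2), the particles therefore stay close to $B_\alpha\cup\Gamma_\alpha$ until they leave $\cD$, and they leave with $u>r/2$. For $r\ge R$ this inequality persists. Indeed, where $u=r/2$, \eqref{uLp} and \eqref{far} give
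$$\tfrac d{d\tau}(u-r/2)\ge\tfrac5{36}r-|\kappa_\alpha\cE|>0 .$$
So no particle enters $\cD$, and $m(\tau,R)\le2\bar M$. For $r\ge R$ and $\sigma=\min(\tau,2\ln(r/R))$ we get
$$m(\tau,r)\le e^\sigma m(\tau-\sigma,re^{-\sigma/2})\le2\bar M(r/R)^2 .$$
Hence $|\cE|\le2\bar M/R^2$ for $r\ge R$. By \eqref{uLp}, $p$ is bounded on the supports, so $\varrho$ is bounded. Thus
$$|e|\le\min(Cr,\|\varphi\|/r^2)\lesssim\|\varphi\|^{1/3}.$$
For small $\eps_1$ both assumptions hold at $\tau=0$ and are strictly improved. They hold on $[0,T]$ by continuity, and (1) follows.

The smoothing error $G^\alpha=(F^\alpha(0)-F^\alpha_\zeta)\one_\cD$ is bounded. It tends to $0$ in $L^1$ as $\delta\to0$, uniformly in $\zeta$. Its support lies near $\Gamma_\alpha$, apart from a piece near $r=R$ that moves outward and leaves at once. So Lemma \ref{bag}(2) gives (2), with a distance as small as we like. The slices of the compact sets $\Gamma_\alpha$ are null. It follows that $\varrho-\bar\varrho$ is uniformly small on $r\le R/2$. Since $\partial_re=\varrho-\bar\varrho-2e/r$, the hypotheses of Lemma \ref{bag}(4) hold for $\tau\ge0$. They hold for $\tau<0$ because $Z$ is finite-dimensional.

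In $\cD$, the difference $F^\alpha-\bar F^\alpha$ is transported by the perturbed flow, with zero inflow, source $-\kappa_\alpha\varphi\,|y|^{-3}y\cdot\nabla_w\bar F^\alpha$, and a jump $G^\alpha$ at $\tau=0$. Duhamel's formula gives
$$\varphi(\tau)=\int_{-\infty}^\tau\cK^\varphi(\tau,\sigma)\varphi(\sigma)\,d\sigma+\varphi_G(\tau),$$
where $\varphi_G$ is the enclosed charge of the transported $G^\alpha$. By Lemma \ref{bag}(4),
$$\|\varphi_G(\tau)\|\lesssim\min\Big(e^\tau\sum_\alpha\|G^\alpha\|_1,\ e^{-2\mu\tau}\Big)\le\vartheta(\delta)e^{-\mu\tau}.$$
Lemma \ref{kernel} now gives (3).
\end{proof}

\section{Proofs of Theorems}\label{s:proofs}

\begin{proof}[Proof of Theorem \ref{T2}]
By Lemmas \ref{ions}, \ref{tune} and \ref{electrons}, each point of $\cS$ has a neighborhood and four fixed values of $\kappa$ that define a map $S\mapsto(\widetilde P_1,\widetilde P_2,\widetilde Q_1,\widetilde Q_2)$. Its values satisfy \eqref{SP}--\eqref{SC}. Their densities are at most $b^{100}$, since the factors are at most $b^3$ and $|w|\le R$ on each bag.

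These densities are equicontinuous on compact subsets of $(0,R]$, uniformly over all the neighborhoods. To see this, write $l=L^2$. Invariance of $B$ means
$$\partial_r(u\one_B)+\partial_u(\dot u\one_B)+\partial_l(\tfrac23l\one_B)=\one_B .$$
Test this against $\chi(u/\eta)/u$, where $\chi$ is smooth, vanishes near $0$, and equals $1$ outside $[-1,1]$. We find that $\iint\chi(u/\eta)\one_B\,du\,dl$ has $r$-derivative $O(1/\eta)$. It differs from $\iint\one_B\,du\,dl$ by $O(\eta)$. The result is a $C^{1/2}$ bound depending only on $b$ and the compact subset.

Each local map is continuous. Let $S_n\to S$, so that the fields converge uniformly. A point of $B$ has a backward orbit that enters the open set $W$, so it lies in $B_n$ for large $n$. Conversely, $W_n$ eventually lies in any neighborhood of $\overline W$. By Lemma \ref{bag}(1) and (2), $B_n$ then lies in the union of $B$ and an arbitrarily small neighborhood of $\Gamma$. Thus $\one_{B_n}\to\one_B$ in $L^1$, and by equicontinuity the densities converge locally uniformly.

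Combine the local maps by a locally finite partition of unity on the metrizable space $\cS$. This gives a continuous map of the closed convex set $\cS$ into a compact subset of itself. By the Schauder-Tychonoff theorem it has a fixed point. Only finitely many members of the partition are nonzero there. So the fixed point is a finite positive combination of bags of regular wells for its own field.

Each of these bags defines a species, with $q_\alpha=\operatorname{sgn}\kappa$ and $m_\alpha=1/|\kappa|$. The bags are invariant, so they solve the Vlasov equations. By Lemma \ref{bag}(1) the density is continuous at the origin, and hence $\bar\cE\in C^1$. It is nonzero by Lemma \ref{shape}(2). Finally $|\kappa_\alpha|\le b^{5.1}$ and $\bar M\lesssim bR^{3/2}=b^{8.5}$, while $R^3=b^{15}$. This gives \eqref{far}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
\emph{The linear evolution.} Let $\mathcal X$ be the space of histories $h:(-\infty,0)\to X$ with norm $\int e^{\mu\sigma}\|h(\sigma)\|d\sigma$. Extend $h$ to $[0,1]$ by solving
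$$h(\tau)=\int_{-\infty}^\tau\cK(\tau-\sigma)h(\sigma)\,d\sigma,$$
and put $\cL h=h(1+\cdot)$. The part of $\cL h$ on $(-\infty,-1)$ is a shift, of norm $e^{-\mu}$. The part on $(-1,0)$ depends boundedly on the forcing $\int_{-\infty}^0\cK(\cdot-\sigma)h(\sigma)d\sigma$. This forcing is a compact operator of $h$. Indeed, by Lemma \ref{kernel}, the functions $e^{-\mu\sigma}\cK(\cdot-\sigma)\phi$ with $\sigma\le0$ and $\|\phi\|\le1$ form a precompact subset of $C([0,1];X)$.

So the essential spectral radius of $\cL$ is at most $e^{-\mu}$. Choose $\lambda\in(e^{-\mu},1)$ such that no point of the spectrum has modulus $\lambda$. Let $\Pi$ be the spectral projection for the moduli larger than $\lambda$. It has finite rank. If
\begin{equation}\label{LPerron}
h_{j+1}=\cL h_j+n_j,\qquad \|n_j\|\le\eps\lambda^j,\qquad \|h_0\|\le\eps,\qquad \Pi h_0=-\sum_{j\ge0}\cL^{-j-1}\Pi n_j,
\end{equation}
then $\|h_j\|\le C\eps\lambda^j$. This follows by summing forward on $\ker\Pi$ and backward on $\operatorname{ran}\Pi$. Smooth histories are dense in $\mathcal X$. We may therefore choose the space $Z$ of Section \ref{s:pert} so that $\Pi:Z\to\operatorname{ran}\Pi$ is bijective.

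\emph{Choice of the data.} For $\zeta\in Z$ with $\|\zeta\|\le\eps$, take the solution from Section \ref{s:pert}. Put $h_j=\varphi(j+\cdot)$ and $n_j=h_{j+1}-\cL h_j$, so that $h_0=\zeta$. Let $\tilde n_j$ be the radial retraction of $n_j$ onto the ball of radius $\eta_0\eps\lambda^j$. For a small fixed $\eta_0\le1$, the continuous map
$$\zeta\mapsto-(\Pi|_Z)^{-1}\sum_{j\ge0}\cL^{-j-1}\Pi\tilde n_j$$
sends the ball $\|\zeta\|\le\eps$ into itself. By Brouwer's theorem it has a fixed point $\zeta$, which determines our data.

We choose $\eta$ small compared with $\eta_0$, and take $\eps_1$ from Lemma \ref{nonlin}. We then choose $\eps$ small compared with $\eps_1$, and finally $\delta$ small with $\vartheta(\delta)\le\eta\eps$. In particular $\|\varphi(0)\|<\eps_1$.

Suppose that $\|\varphi\|<\eps_1$ on $[0,j]$ and that $n_i=\tilde n_i$ for $i<j$. Applying \eqref{LPerron} to the sequence $(\tilde n_i)$ gives $\|h_j\|\le C\eps\lambda^j$. By Lemma \ref{nonlin}(3), Gronwall's inequality and continuity,
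$$\|\varphi(\tau)\|\le C\eps\lambda^j<\eps_1,\qquad j\le\tau\le j+1 .$$
The right side of Lemma \ref{nonlin}(3) is then at most $C\eta\eps\lambda^j$ on this interval. Hence $\|n_j\|\le C\eta\eps\lambda^j\le\eta_0\eps\lambda^j$, that is, $n_j=\tilde n_j$. By induction,
$$\|\varphi(\tau)\|\lesssim\eps\lambda^\tau\qquad\text{for all }\tau\ge0 .$$

\emph{Conclusion.} Lemma \ref{nonlin}(1) now gives part (2) of the theorem and the upper bounds in part (1). The lower bounds follow because $Q(\tau,r)\to\bar Q(r)\ne0$ for some $r$. The origin lies in $W_\alpha$, at positive distance from $\Gamma_\alpha$. For small $\eta$, Lemma \ref{nonlin}(2) therefore gives $F^\alpha=\bar f_\alpha$ on a fixed neighborhood of the origin for all $\tau$. This is the first claim of part (3). It shows that the set $\{x:f^\alpha(t,x,0)=\bar f_\alpha\}$ has volume $\gtrsim t$. Translations in $x$ preserve this volume, and the remaining claims follow.
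\end{proof}

\begin{thebibliography}{99}
\bibitem{BD} C. Bardos and P. Degond, Global existence for the Vlasov-Poisson equation in 3 space variables with small initial data, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 2 (1985), 101--118.
\bibitem{BCP} J. Ben-Artzi, S. Calogero and S. Pankavich, Arbitrarily large solutions of the Vlasov-Poisson system, SIAM J. Math. Anal. 50 (2018); arXiv:1708.02307.
\bibitem{BGK} I. Bernstein, J. Greene and M. Kruskal, Exact nonlinear plasma oscillations, Phys. Rev. 108 (1957), 546--550.
\bibitem{Big} L. Bigorgne, Homeomorphic modified wave operators for the Vlasov-Poisson system, arXiv:2606.06488.
\bibitem{CK} S.-H. Choi and S. Kwon, Modified scattering for the Vlasov-Poisson system, Nonlinearity 29 (2016).
\bibitem{FG} J. Fillmore and P. Goldreich, Self-similar gravitational collapse in an expanding universe, Astrophys. J. 281 (1984), 1--8.
\bibitem{Horst} E. Horst, Symmetric plasmas and their decay, Comm. Math. Phys. 126 (1990), 613--633.
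\bibitem{IR} R. Illner and G. Rein, Time decay of the solutions of the Vlasov-Poisson system in the plasma physical case, Math. Methods Appl. Sci. 19 (1996), 1409--1413.
\bibitem{IPWW} A. Ionescu, B. Pausader, X. Wang and K. Widmayer, On the asymptotic behavior of solutions to the Vlasov-Poisson system, Int. Math. Res. Not. (2022); arXiv:2005.03617.
\bibitem{LP} P.-L. Lions and B. Perthame, Propagation of moments and regularity for the 3-dimensional Vlasov-Poisson system, Invent. Math. 105 (1991), 415--430.
\bibitem{MPB} G. Mattingly, S. Pankavich and J. Ben-Artzi, Arbitrary polynomial decay rates of neutral, collisionless plasmas, arXiv:2502.02678.
\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski and J. Szeftel, On the implosion of a compressible fluid II: singularity formation, Ann. of Math. 196 (2022).
\bibitem{P21} S. Pankavich, Exact large time behavior of spherically symmetric plasmas, SIAM J. Math. Anal. 53 (2021); arXiv:2006.11447.
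\bibitem{P22} S. Pankavich, Asymptotic dynamics of dispersive, collisionless plasmas, Comm. Math. Phys. 391 (2022); arXiv:2106.06912.
\bibitem{Per} B. Perthame, Time decay, propagation of low moments and dispersive effects for kinetic equations, Comm. Partial Differential Equations 21 (1996), 659--686.
\bibitem{Pf} K. Pfaffelmoser, Global classical solutions of the Vlasov-Poisson system in three dimensions for general initial data, J. Differential Equations 95 (1992), 281--303.
\bibitem{Rein} G. Rein, Collisionless kinetic equations from astrophysics: the Vlasov-Poisson system, Handbook of Differential Equations: Evolutionary Equations, Vol. III, Elsevier, 2007.
\bibitem{Sch91} J. Schaeffer, Global existence of smooth solutions to the Vlasov-Poisson system in three dimensions, Comm. Partial Differential Equations 16 (1991), 1313--1335.
\bibitem{Sch21} J. Schaeffer, An improved small data theorem for the Vlasov-Poisson system, Commun. Math. Sci. 19 (2021).
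\bibitem{Wang} Z. Wang, Uniform velocity support for the repulsive Vlasov-Poisson system, arXiv:2611.30914.
\end{thebibliography}

\end{document}
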